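\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\Ab}{\mathbb A}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\La}{\Lambda}
\newcommand{\tO}{\widetilde O}
\newcommand{\es}{\varnothing}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\capa}{Cap}

\title{Oriented percolation in $4+1$ dimensions:\\ logarithmic corrections and\\
infinite canonical super-Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

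\begin{document}
\maketitle

\begin{abstract}
We study critical spread-out oriented percolation at its upper critical
dimension $d=4$, with a range that is large but fixed. We prove that the
expected number of sites reached at time $n$, their mean-square displacement
and the survival probability are asymptotic to constant multiples of
$(\log n)^{1/6}$, $n(\log n)^{1/12}$ and $n^{-1}(\log n)^{1/2}$, as predicted
by field theory, and that the three constants obey a universal relation.
With these normalisations, all $r$-point functions converge to the moment
measures of super-Brownian motion. We also construct the incipient infinite
cluster, and prove that its finite-dimensional distributions converge to those
of infinite canonical super-Brownian motion. The proof is a probabilistic
renormalisation argument and does not use the lace expansion.
\end{abstract}

\section{Introduction}

Large critical clusters in high dimensions are expected to resemble branching
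random walk, and so to have super-Brownian motion (SBM) as their scaling limit.
For spread-out oriented percolation on $\Z^d\times\Z_+$ with $d>4$, the lace
expansion has confirmed this in detail. The two-point function is Gaussian
\cite{NY}, the $r$-point functions converge to the moment measures of SBM
\cite{HS03}, and the survival probability is asymptotic to a multiple of $1/n$
\cite{HHS07,HH13}. The incipient infinite cluster was constructed in
\cite{HHS02}. Van der Hofstad \cite{H06} identified its scaling limit as the
canonical measure of SBM conditioned to survive forever, which he called
{\it infinite canonical super-Brownian motion} (ICSBM). Super-Brownian limits
have recently been obtained for unoriented percolation above six dimensions as
well \cite{BH,CCHS26}.

These results leave out the upper critical dimension itself. For oriented
percolation, mean-field exponents are impossible when $d<4$ \cite{Sa02}. When
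$d=4$ the triangle diagram diverges, and the known Gaussian and super-Brownian
limits require the range of the model to tend to infinity with time
\cite{DP,HSa}. For a fixed range, field theory predicts mean-field behaviour
modified by powers of $\log n$. See Janssen and Stenull \cite{JS} for the
predictions and Grassberger \cite{Gr} for simulations. As far as we know, not
even the leading powers of $n$ have been established.

In this paper we prove the predictions for the number of sites, the
displacement and the survival probability, for every sufficiently large fixed
range. We then show that the scaling limits found in \cite{HS03,H06} persist at
$d=4$.

The difficulty is that the interaction does not stay small. At each length
scale, two branches of the cluster meet with a small probability, but the sum
over scales diverges. The factor by which a branch point is suppressed therefore
tends to zero, and diagrammatic bounds that ignore this factor are useless. We
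define the factor as a non-intersection probability for three clusters, each
seen from a typical point. We show that the view from a typical point forgets
the distant past polynomially fast. This lets us insert the correct factor at
every branch point, after which one step of inclusion-exclusion shows how it
changes from one scale to the next.

The paper has three parts. Section \ref{sec-results} states the results and
sets up an induction on scales. Sections \ref{sec-higher}--\ref{sec-flow} carry
out the induction. Section \ref{sec-limit} derives the scaling limits, and ends
with notes on related work. Apart from standard facts about SBM and martingales,
we use only the Harris, BK and tree-graph inequalities \cite{AN,Grim}, and the
finiteness of the expected cluster size below the critical point \cite{AB}.

\section{Spread-out oriented percolation in $4+1$ dimensions}
\label{sec-results}

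\subsection{Model and main results}

Let $D$ be the uniform distribution on $\{x\in\Z^4:0<\|x\|_\infty\le L\}$. The
directed bonds $((x,t),(y,t+1))$ are occupied independently, with probability
$pD(y-x)$. For finite $A\subset\Z^4$, let $\xi^A_t$ be the set of $y$ such that
an occupied path leads from $A\times\{0\}$ to $(y,t)$, and let
$\xi_t=\xi_t^{\{0\}}$. Put
\[
\tau_t(x)=\Pb(x\in\xi_t),\qquad \tau_t=\Eb|\xi_t|,\qquad
R_t^2=\frac1{\tau_t}\sum_x|x|^2\tau_t(x),\qquad \theta_t=\Pb(\xi_t\ne\es).
\]
In convolutions and norms, $\tau_t$ stands for the function $\tau_t(\cdot)$.
The critical point is $p_c=\inf\{p:\lim_t\theta_t>0\}$.

\begin{theorem}\label{thm-log}
There is an $L_0$ such that for $L\ge L_0$ and $p=p_c$, as $n\to\infty$,
\[
\tau_n\sim c_\tau(\log n)^{1/6},\qquad R_n^2\sim c_R\,n(\log n)^{1/12},\qquad
\theta_n\sim c_\theta\,\frac{(\log n)^{1/2}}n .
\]
The constants $c_\tau,c_R,c_\theta\in(0,\infty)$ depend on $L$ and satisfy
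$c_\tau/(c_R^2c_\theta^2)=\pi^2/12$.
\end{theorem}

Let $\N_0$ be the canonical measure of SBM on $\R^4$, normalised as in
\cite{H06}, so that $\N_0(X_t(1)>0)=2/t$. With $e_k(x)=e^{ik\cdot x}$, its
moment measures have Fourier transforms
$\hat M^{(l)}_{\vec t}(\vec k)=\N_0\big(\prod_{j=1}^lX_{t_j}(e_{k_j})\big)$.
This is a sum over binary trees with $l$ labelled leaves, integrated over the
branching times. An edge of duration $s$ contributes $e^{-|k|^2s/8}$, where $k$
is the sum of the $k_j$ at the leaves descending from it \cite{HS03,H06}. Define
\[
X_{n,t}(f)=\frac{\theta_n}{2\tau_n}\sum_{x\in\xi_{\lfloor nt\rfloor}}f(x/R_n).
\]

\begin{theorem}\label{thm-sbm}
Let $L\ge L_0$ and $p=p_c$. For all $l\ge1$, $\vec t\in(0,\infty)^l$ and
$\vec k\in\R^{4l}$,
\[
\lim_{n\to\infty}\frac2{\theta_n}\,\Eb\prod_{j=1}^lX_{n,t_j}(e_{k_j})
=\hat M^{(l)}_{\vec t}(\vec k).
\]
Conditionally on $\xi_n\ne\es$, the finite-dimensional distributions of
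$(X_{n,t})_{t>0}$ converge to those of $\N_0(\,\cdot\mid X_1(1)>0)$.
\end{theorem}

ICSBM is the law whose restriction to the times $[0,t]$ has density $X_t(1)$
with respect to $\N_0$. Its moment measures are
$\hat M^{(l+1)}_{t,\vec t}(0,\vec k)$, for any $t\ge\max_jt_j$ \cite{H06}.

\begin{theorem}\label{thm-iic}
Let $L\ge L_0$ and $p=p_c$. For every cylinder event $E$, the limits
\[
\lim_{n\to\infty}\frac1{\tau_n}\sum_x\Pb(E,\,x\in\xi_n)
\qquad\text{and}\qquad \lim_{n\to\infty}\Pb(E\mid\xi_n\ne\es)
\]
exist and agree. They define a probability measure $\Pb_\infty$ under which the
cluster of the origin is infinite. Under $\Pb_\infty$, the moment measures and
the finite-dimensional distributions of $(X_{n,t})_{t>0}$ converge to those of
ICSBM.
\end{theorem}

\subsection{The induction hypotheses}

Until Section \ref{sec-close}, $p$ is any number with $|p-1|\le1/L$. Let $\F_t$
be generated by the bonds up to time $t$. The {\it backward cluster} $\eta^y_s$
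consists of the sites at a given time that are connected to $y$ at $s$ steps
later. It is independent of the past and has the law of $\xi^{\{y\}}_s$. The
{\it twin} $\xi'_t$ is obtained from $\xi_{t-1}$ by using an independent copy of
the last layer of bonds. Given $\F_{t-1}$, the variables $\one\{x\in\xi_t\}$ and
$\one\{x\in\xi'_t\}$, $x\in\Z^4$, are all independent. So $\xi_t$ and $\xi'_t$
may be interchanged in any fixed region without changing their joint law.

The cluster seen from a typical point has the law
\[
\Pi_t(\cdot)=\frac1{\tau_t}\sum_z\Pb\big(z\in\xi_t,\ (\xi_t-z,\xi'_t-z)\in\cdot\,\big)
\]
on pairs $(\xi,\xi')$. Put $q_t(u)=\Pi_t(u\in\xi')$, which equals
$\Pi_t(u\in\xi)$ for $u\ne0$, and $q_t(u,u')=\Pi_t(u,u'\in\xi)$.

Let $\B(\rho)=\{x\in\Z^4:|x|\le\rho\}$. A set is {\it $r$-small} if it lies in
$\B(\sqrt r)$ and has at most $r$ points. A {\it test of size $r$} is a pair
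$T=(B,B')$ of $r$-small sets. It defines the events
\[
T_t(z)=\{z\in\xi_t,\ \xi_t\cap(z+B)=\es,\ \xi'_t\cap(z+B')=\es\},
\]
and we write $\Pi_t(T)=\tau_t^{-1}\sum_z\Pb(T_t(z))$. We use $\Pb^A$ when the
cluster starts from $A$.

Let $f_t(x)=\tau_t(x)/\tau_t$ and $\sigma_t^2=tv_t=\sum_xx_1^2f_t(x)$, so that
$R_t^2=4tv_t$ and $v_1\asymp L^2$. Put
\[
\La_t=L^4+\log t,\qquad \kappa_*=\frac1{32\pi^2v_1^2},\qquad
\ell_t=1+6\kappa_*\log t\asymp\La_t/L^4 .
\]
We use large constants $K$, $W_0$, $N_0$, chosen in this order and before $L$,
with $N_0$ dyadic (a power of $2$). For dyadic $m$, let $r_m=m\La_m^{-W_0}$ and
$\rho_m^2=m\La_m^{-2W_0}$. Let $\B_m=\B(\rho_m)$ if $\rho_m\ge1$, and $\B_m=\es$
otherwise.

We now define the two factors that are renormalised. Let $\prec$ be the
lexicographic order on $\Z^4$. Take three independent samples from $\Pi_m$. Call
the first $(\xi,\xi')$, and call the first components of the others $\eta$ and
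$\zeta$. Put
\begin{equation}\label{e:conflict}
\I=\big(\xi'\cap(\eta\cup\zeta)\big)\cup\{u\in\xi\cap\eta\cap\zeta:u\prec0\}.
\end{equation}
The {\it vertex factor} $V_m$ is the probability that $\I\cap\B_m=\es$. The
{\it junction factor} $J_m$ is the probability that $\xi\cap\eta\cap\B_m$
contains no $u\prec0$.

For dyadic $N\ge N_0$, the hypothesis $\mathrm H(N)$ consists of the following
statements, for all $1\le t\le N$ and all dyadic $m\le N/2$.
\begin{itemize}
\item[(H1)] The numbers $\tau_t\ell_t^{-1/6}$, $(v_t/v_1)\ell_t^{-1/12}$ and
$V_m\ell_m^{2/3}$ lie in $[\frac14,4]$.
\item[(H2)] $\|f_t\|_\infty\le\sigma_t^{-4}$ and
$\sum_xf_t(x)\cosh(x_1/\sigma_t)\le2$.
\item[(H3)] Let $\vep_t=t^{-1/2}+\La_t^{-3/5}$. If $t\ge N_0/4$, then for
$k\in[-\pi,\pi]^4$,
\[
|\hat f_t(k)-e^{-\sigma_t^2|k|^2/2}|\le\vep_t\min\{1,(\sigma_t|k|/4)^4\}.
\]
\item[(H4)] $\theta_t\le200\,\ell_t^{1/2}/t$.
\item[(H5)] If $\B_m\ne\es$, then for each test $T$ of size $r_m$ there is an
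$h\ge0$ with $\|h\|_1\le\La_m^{-K}$ such that, for all finite $A$,
\[
\big|\Pb^A(T_m(0))-\Pi_m(T)\Pb(0\in\xi^A_m)\big|\le\sum_{x\in A}h(x).
\]
\end{itemize}
We measure the distance from criticality by $\mu_t=2\log(\tau_t/\tau_{t/2})$.

\begin{prop}\label{prop-ind}
Let $L$ be large. Then $\mathrm H(N_0)$ holds. If $N\ge N_0$ is dyadic and
\begin{equation}\label{e:mass}
|\mu_t|\le\La_t^{-1/2}\qquad\text{for all dyadic }2\le t\le N,
\end{equation}
then $\mathrm H(2N)$ holds.
\end{prop}

We check $\mathrm H(N_0)$ here. For $t\le N_0$, comparison with branching random
walk shows that $p^tD^{*t}(x)-\tau_t(x)$ is non-negative with sum $O(L^{-4})$.
Also $\B_m=\es$ for $m\le N_0$. This gives (H1), (H5) and
\begin{equation}\label{e:massbase}
\mu_t=t\log p+O(L^{-4})\qquad(t\le N_0).
\end{equation}
A standardised sum of independent symmetric uniform variables has density at
most $2^{-1/2}$, and its hyperbolic cosine has mean at most $e^{1/2}$. This
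gives (H2) for large $L$. The expansion
$\log\hat D(k)=-v_1|k|^2/2+O(L^4|k|^4)$ near $0$ and the bound
$|\hat D(k)|\le1-c\min\{1,L^2|k|^2\}$ give (H3), with $C/t+O(L^{-4})$ in place
of $\vep_t$. Finally (H4) holds because a critical Poisson branching process
survives $t$ generations with probability at most $2/t$.

\subsection{Conventions}

In Sections \ref{sec-higher}--\ref{sec-flow} we assume $\mathrm H(N)$ and
\eqref{e:mass}. We write
\[
\La=\La_N,\quad\ell=\ell_N,\quad Z=\tau_N,\quad v=v_N,\quad V=V_{N/2},\quad
\alpha=VZ^2/v .
\]
By (H1),
\begin{equation}\label{e:budget}
Z\asymp\ell^{1/6}\le\La^{1/6},\qquad \alpha^2\asymp Z/\La .
\end{equation}
Several estimates lose a few powers of $Z$, and \eqref{e:budget} is what makes
this affordable.

The constants $c,C$ are absolute. In particular, an exponent in $\La^C$ does not
depend on $K$ or $W_0$. We write $\delta$ for any bound of the form $\La^{C-K}$,
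and take $K$ so large that each such bound is at most $\La^{-10}$. A quantity is
{\it negligible} if it is at most $e^{-c\La^2}$. Clusters of age at most $2N$
lie in $\B(4LN)$, which has at most $e^{C\La}$ points. So negligible errors
remain negligible in all our sums, and we usually omit them.

A time, or a squared distance, is {\it in the window} if it is at least
$N\La^{-W}$ for a constant $W$. We write $a\lesssim b$, or $a=\tO(b)$, if
$|a|\le(\log\La)^{C(W)}b$. Statements about the window hold once $\La$ is large
in terms of $W$. The induction uses finitely many values of $W$, so it suffices
to take $L$ large. For $t\le 2N$ in the window, $\La_t/\La$ and $\ell_t/\ell$
are $1+\tO(1/\La)$. During the induction, $o(1)$ denotes a quantity that is
small, uniformly in $N$, when $N_0$ and then $L$ are large.

To {\it choose} $m\le x$ means to take the largest dyadic $m\le\max\{x,1\}$. A
dyadic $m$ in the window is {\it admissible} for some given times if $m=1$ or
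all these times are at least $2m$.

The first scales are degenerate. If $\B_m=\es$ for some $m$ in the window, then
$N$ is at most a power of $\La$. In that case all positive times are in the
window, $\ell\asymp Z\asymp V\asymp1$, and $J_m=V_m=1$. Conditions imposed
inside $\B_m$ are then void, and the replacements below are identities.

\section{The higher-point functions}
\label{sec-higher}

\subsection{Crude bounds}

Put
\[
\varphi_t(x)=\frac{(1+|x|/\sqrt{vt})^{-10}}{(vt)^2},\qquad
\psi(u)=\frac1{v+|u|^2},\qquad
\Psi(z_1,z_2,z_3)=\sum_{i}\prod_{j\ne i}\psi(z_j-z_i).
\]
Since $\tau_{a+b}(x)\le(\tau_a*\tau_b)(x)$, (H1) and (H2) give
$\tau_t(x)\le C\sigma_t^{-4}\min\{Z,Z^2e^{-c|x|/\sigma_t}\}$. Hence, for
$1\le t\le N$,
\begin{equation}\label{e:env}
\tau_t(x)\le\La\varphi_t(x),\qquad\text{and}\qquad
\tau_t(x)\lesssim Z\varphi_t(x)\ \text{ if $t$ is in the window.}
\end{equation}
We use the elementary bounds $\varphi_s*\varphi_t\le C\varphi_{s+t}$,
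$\sum_{s\ge1}\varphi_s\le C\psi/v$ and $(\psi*\varphi_s)(x)\le C/(vs+|x|^2)$.
The first two remain true with the exponent $8$ in place of $10$. Together with
$vs+|z_3-z_1|^2\le2(vs+|z_3-x|^2)(1+|x-z_1|^2/(vs))$, they give
\begin{equation}\label{e:diagram}
\sum_{s\ge1}\sum_x\frac{\varphi_s(z_1-x)\varphi_s(z_2-x)}{vs+|z_3-x|^2}
\le\frac Cv\Psi(z_1,z_2,z_3).
\end{equation}
The tree-graph inequality gives
\begin{equation}\label{e:tree}
\tau_tq_t(u)\le\sum_{s=1}^t\tau_{t-s}\,(\tau_s*\tau_s)(u).
\end{equation}
For three points, we cut the tree at its last branching time and use
\eqref{e:diagram}. Thus, for $t\le N$,
\begin{equation}\label{e:crude}
q_t(u)\le\La^C\psi(u),\qquad q_t(u,u')\le\La^C\Psi(0,u,u').
\end{equation}
The same bounds hold for the probabilities that the points lie in $\xi\cup\xi'$.

\begin{lemma}\label{lem-reg}
Let $1\le t\le N$ and let $A$ be $t$-small. Outside an event of negligible
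probability, $\xi^A_t$ lies in $\B(\La^C\sqrt t)$ and has at most $\La^Cr$
points in every ball of radius $\sqrt r$, for all $r\ge1$. In particular, it is
$\La^Ct$-small.
\end{lemma}

\begin{proof}
The first claim follows from (H2). For the second, let $Q$ be a ball of radius
$\sqrt r$, and bound $\Eb|\xi^A_t\cap Q|^j$ by the tree-graph inequality. There
are at most $(Cj)^{2j}$ shapes of forest, each with at most $2j$ lines. Split a
forest into $j$ paths, each of which ends at a leaf and starts in $A$ or on an
earlier path. Sum over the positions on the paths in reverse order. A path of
duration $s$ with $i$ lines has a line of duration at least $s/j$, so by
\eqref{e:env} it contributes at most $\La^{Ci}\min\{1,(jr/s)^2\}$. Summing over
its starting time, or over its starting point in $A$, gives at most
$\La^{Ci}jr$. Hence $\Eb|\xi^A_t\cap Q|^j\le(\La^Cj^3r)^j$. Now apply Markov's
inequality with $j=\lceil\La^2\rceil$.
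\end{proof}

\subsection{Replacement}

\begin{lemma}\label{lem-rep}
Let $m$ be dyadic and in the window, with $\B_m\ne\es$ and $2m\le t\le N$. Let
$T,T^i$ be tests of size $r_m$.
\begin{itemize}
\item[(a)] $|\Pb(T_t(z))-\Pi_m(T)\tau_t(z)|\le\delta\varphi_t(z)$ for all $z$.
\item[(b)] If $u_1,\dots,u_j$ are at mutual distances at least $\La^C\sqrt m$,
then
\[
\sum_z\Big|\Pb\Big(\bigcap_iT^i_t(z+u_i)\Big)
-\Pb(z+u_i\in\xi_t\text{ for all }i)\prod_i\Pi_m(T^i)\Big|
\]
is at most $\delta\psi(u_2-u_1)$ for $j=2$, and at most
$\delta\Psi(u_1,u_2,u_3)$ for $j=3$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply (H5) with $A=\xi_{t-m}-z$. The error in (a) is at most
$\|\tau_{t-m}\|_\infty\|h\|_1\le\delta t^{-2}$, and it is negligible for
$|z|>\La^C\sqrt t$. This proves (a).

By (H2), up to a negligible error we may ignore paths that move further than
$\frac14\La^C\sqrt m$ in the last $m$ steps. The events in (b) are then
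independent given $\F_{t-m}$, and each function $h$ may be restricted to
$\B(\frac14\La^C\sqrt m)$. Multiply out the $j$ estimates (H5). The error is
bounded by a fixed number of terms
\[
\sum_z\sum_{w_1,\dots,w_j}\Pb(z+u_i+w_i\in\xi_{t-m}\text{ for all }i)\prod_ih_i(w_i).
\]
Here all $h_i$ are supported in that ball and have $\|h_i\|_1\le\La$, and one of
them has $\|h_i\|_1\le\delta$. Now use \eqref{e:crude}.
\end{proof}

We use the lemma as follows. Consider an event for two or three independent
clusters which requires them to contain some marked points, and which forbids
certain intersections inside the translates of $\B_m$ to these points. Given all
the clusters but one, the event imposes a test on the remaining cluster at each
marked point. By Lemma \ref{lem-reg} these tests have size
$\La^C\rho_m^2\le r_m$, outside a negligible event. So we can exchange this
cluster, near each marked point, for an independent sample from $\Pi_m$, and
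then go on to the next cluster. In the end the local conditions become factors
$J_m$ or $V_m$, multiplying the probability that the clusters contain the marked
points. We call this {\it replacement at scale $m$}.

Whenever a cluster has several marked points, its starting point will be summed
over, so that (b) applies. If $\xi_t$ has one marked point, we may use (H5)
directly. This allows any starting set, and allows conditioning on $\F_{t-m}$.

\subsection{The three- and four-point functions}

Branch points are located by an exact formula. For a set $B$ and a function $F$,
\begin{equation}\label{e:cov}
\Cov\big(F(\xi_t),\one\{\xi_t\cap B\ne\es\}\mid\F_{t-1}\big)
=\Eb\big[F(\xi'_t\cup(\xi_t\cap B))-F(\xi'_t);\ \xi'_t\cap B=\es\mid\F_{t-1}\big].
\end{equation}
Indeed, given $\F_{t-1}$ and $\xi'_t\cap B=\es$, the set
$\xi'_t\cup(\xi_t\cap B)$ has the law of $\xi_t$ given $\F_{t-1}$.

For times $s,s'$ that will be clear from the context, let $\Gamma_t(y,y')$ be
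the covariance of $\Pb(y\in\xi_{t+s}\mid\F_t)$ and
$\Pb(y'\in\xi_{t+s'}\mid\F_t)$ given $\F_{t-1}$. Let $\eta,\zeta$ be independent
copies of $\eta^y_s,\eta^{y'}_{s'}$. By \eqref{e:cov},
\begin{align}
\Gamma_t(y,y')&=\Pb\big(\xi_t\cap\eta\cap\zeta\ne\es,\
\xi'_t\cap(\eta\cup\zeta)=\es\mid\F_{t-1}\big)\nonumber\\
&=\sum_x\Pb\big(x\in\xi_t\cap\eta\cap\zeta,\ \I_x=\es\mid\F_{t-1}\big),
\label{e:Gamma}
\end{align}
where $\I_x$ is the set \eqref{e:conflict} for the clusters shifted by $-x$. Let
$\Gamma^+_t\ge\Gamma_t$ be the same sum with the weaker condition
$\I_x\cap\B_m=\es$.

\begin{lemma}\label{lem-upper}
Let $t\le N$ be in the window.
\begin{itemize}
\item[(a)] If $v+|u|^2$ is in the window, then $q_t(u)\lesssim\alpha\psi(u)$.
\item[(b)] If $N\ge e^L$ and $|u|^2,|u'|^2,|u-u'|^2$ are in the window, then
$q_t(u,u')\lesssim Z\alpha^2\Psi(0,u,u')$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $C'$ be a sufficiently large absolute constant.

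(a) Choose $m\le\La^{-C'}\min\{t,v+|u|^2\}$. If $m=1$, we are in the degenerate
case and \eqref{e:tree} suffices. Otherwise $u\ne0$, and
\begin{equation}\label{e:three}
\Pb(z,z+u\in\xi_t)=\tau_t(z)\tau_t(z+u)+\sum_{s=1}^{t-1}\Eb\Gamma_{t-s}(z,z+u).
\end{equation}
For $s,t-s\ge2m$, replacement at scale $m$ in $\Gamma^+$ gives
\begin{equation}\label{e:pers}
\sum_z\Eb\Gamma_{t-s}(z,z+u)\lesssim VZ^3\varphi_s(u).
\end{equation}
The sum over $s$ is $\tO(Z\alpha\psi(u))$. For the remaining terms of
\eqref{e:three} we drop the condition on $\I_x$ and use \eqref{e:env}. They
contribute at most $\La^C(m/t+m/|u|^2)\psi(u)\le\La^{-1}Z\alpha\psi(u)$.

(b) Let $(z_1,z_2,z_3)$ be a translate of $(0,u,u')$. Choose $m$ at most
$\La^{-2C'}$ times the minimum of $t$ and the three squared distances. We
telescope $\Eb\prod_i\Pb(z_i\in\xi_t\mid\F_a)$ from $a=0$ to $a=t$. Put $s=t-a$,
let $\eta_i$ be independent copies of $\eta_s^{z_i}$, and let
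$F_i=\one\{\xi_a\cap\eta_i\ne\es\}$. Given $\F_{a-1}$ and the $\eta_i$, the
increment at time $a$ is
\[
\Cov(F_1F_2,F_3)+\Cov(F_1,F_2)\,\Eb F_3 .
\]
By \eqref{e:cov}, its mean is at most a fixed number of terms
\begin{equation}\label{e:four}
\sum_{x,w}\Pb\big(x\in\xi_a\cap\eta_i\cap\eta_j,\ \I_x\cap\B_m=\es,\
x+w\in\tilde\xi_a\big)\,\tau_s(z_k-x-w).
\end{equation}
Here $\{i,j,k\}=\{1,2,3\}$, the set $\I_x$ is formed with $\eta_i,\eta_j$, and
$\tilde\xi_a$ is $\xi_a$, $\xi'_a$ or a second twin. For $w\notin\B_m$ we may
take $\tilde\xi_a=\xi_a$.

Sum over the translates, and suppose that $a\ge2m$ and $s\ge\La^{C'}m$. For
$|w|\ge\La^C\sqrt m$, use replacement and (a). For smaller $w$, use
\eqref{e:crude} and $\sum_{|w|\le\La^C\sqrt m}\psi(w)\le\La^{C}m$. The result is
\begin{multline*}
\lesssim Z^4\sum_x\varphi_s(z_i-x)\varphi_s(z_j-x)
\big(V\alpha\,\psi*\varphi_s+\La^Cm\,\varphi_s\big)(z_k-x)\\
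\lesssim Z^4V\alpha\sum_x\frac{\varphi_s(z_i-x)\varphi_s(z_j-x)}{vs+|z_k-x|^2}.
\end{multline*}
By \eqref{e:diagram}, the sum over $s$ is $\tO(Z^2\alpha^2\Psi)$, which is the
required bound on $\tau_tq_t(u,u')$. If $s<\La^{C'}m$, then \eqref{e:four} is
negligible, because $z_i$ and $z_j$ are too far apart. The terms with $a<2m$,
and the initial product at $a=0$, contribute at most $\La^C(m/t)\Psi$ by the
crude bounds.
\end{proof}

Since $q_t(u)$ is negligible for $|u|>\La^C\sqrt N$, part (a) shows that, for
$m$ and $s,t\le N$ in the window,
\begin{equation}\label{e:bubble}
\sum_{u\notin\B_m}q_s(u)q_t(u)\lesssim\alpha^2,\qquad\text{and}\qquad
q_t(0)\lesssim\alpha^2\ \text{ if }\B_m=\es .
\end{equation}

\begin{lemma}\label{lem-vertex}
Let $m$ be admissible for $t,s,s'\le N$. Then
\begin{equation}\label{e:vertex}
\sum_{y,y'}\Eb\Big|\Eb[\Gamma_t(y,y')\mid\F_{t-m}]
-V_m\sum_x\Pb(x\in\xi_t\mid\F_{t-m})\tau_s(y-x)\tau_{s'}(y'-x)\Big|
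\lesssim VZ^3\alpha^2,
\end{equation}
and almost surely
\begin{equation}\label{e:vertexup}
\sum_{y,y'}\Eb[\Gamma_t(y,y')\mid\F_{t-m}]
\le V_m\tau_s\tau_{s'}\Eb\big[|\xi_t|\mid\F_{t-m}\big]+\delta|\xi_{t-m}| .
\end{equation}
\end{lemma}

\begin{proof}
By replacement, $\Eb[\Gamma^+_t(y,y')\mid\F_{t-m}]$ equals the second term in
\eqref{e:vertex}, up to errors whose sum over $y,y'$ is at most
$\delta|\xi_{t-m}|$. This gives \eqref{e:vertexup}. To compare $\Gamma^+_t$ with
$\Gamma_t$, choose $m'\le\La^{-2K}\rho_m^2$. Then
\[
\sum_{y,y'}\Eb(\Gamma^+_t-\Gamma_t)(y,y')\le\tau_t\tau_s\tau_{s'}
\sum_{u\notin\B_m}(\Pi_t\otimes\Pi_s\otimes\Pi_{s'})(\I\cap\B_{m'}=\es,\ u\in\I).
\]
If $u\in\I$, then $u$ lies in one of $\xi'\cap\eta$, $\xi'\cap\zeta$ and
$(\xi\cap\eta)\setminus\{0\}$. Replacement at scale $m'$, with marked points $0$
and $u$, and \eqref{e:bubble} show that the last sum is $\tO(V\alpha^2)$.
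\end{proof}

\section{The two-point function and the survival probability}
\label{sec-two}

\subsection{Joining two clusters}

\begin{lemma}\label{lem-glue}
Let $m$ be admissible for $a,b\le N$. Then
\begin{equation}\label{e:glueup}
\tau_{a+b}(y)\le J_m(\tau_a*\tau_b)(y)+\delta\varphi_{a+b}(y).
\end{equation}
If $A=\{0\}$ or $|A|\le\La^{-C}a$, then
\begin{equation}\label{e:glue}
\sum_y\Eb\Big|\Pb(y\in\xi^A_{a+b}\mid\F_{a-m})
-J_m\sum_z\Pb(z\in\xi^A_a\mid\F_{a-m})\tau_b(y-z)\Big|\lesssim|A|Z^3/\La .
\end{equation}
\end{lemma}

\begin{proof}
We have $y\in\xi^A_{a+b}$ exactly when $I=\xi^A_a\cap\eta^y_b$ is non-empty. Let
$Y$ count the $z\in I$ that are not preceded by a point of $I\cap(z+\B_m)$. Then
$Y-\one\{I\ne\es\}$ is non-negative, and is at most the number of pairs
$z\ne z'$ in $I$ with $z'-z\notin\B_m$. Replacement in $Y$ gives
\eqref{e:glueup}, and gives the second term in \eqref{e:glue} with total error
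$\delta|A|$. By the BK inequality,
\[
\Pb(z,z'\in\xi^A_a)\le\sum_{x\in A}\Pb(z,z'\in\xi^{\{x\}}_a)
+\sum_{x\ne x'\in A}\tau_a(z-x)\tau_a(z'-x').
\]
So by \eqref{e:bubble}, \eqref{e:crude} and \eqref{e:budget}, the expected
number of pairs, summed over $y$, is
\begin{equation}\label{e:farpairs}
\sum_{z'-z\notin\B_m\cup\{0\}}\Pb(z,z'\in\xi^A_a)\,\tau_bq_b(z'-z)
\lesssim|A|Z^2\alpha^2+\La^C\frac{|A|(|A|-1)}a\lesssim\frac{|A|Z^3}\La .
\end{equation}
This proves \eqref{e:glue}.
\end{proof}

\begin{lemma}\label{lem-slow}
For $t\le2N$ and dyadic $m\le N/2$ in the window, each of $\tau_t/Z$, $v_t/v$,
$V_m/V$ and $ZJ_m$ is $1+\tO(\La^{-1/2})$. Moreover,
\begin{equation}\label{e:double}
\mu_{2N}=2\mu_N+\tO(\La^{-2/3}).
\end{equation}
\end{lemma}

\begin{proof}
The claim for $V_m$ follows from \eqref{e:vertex} with $t=s=s'=N$, since
$\Eb\Gamma_t$ does not depend on $m$.

By \eqref{e:glue}, $\tau_{a+b}=J_m\tau_a\tau_b+\tO(Z\La^{-2/3})$. Taking
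$a=b=N/2$ gives $J_m\asymp1/Z$ for $m\le N/4$, and hence $\tau_{a+b}\asymp Z$
for all $a,b\le N$ in the window. Taking $a=b=N$ shows that all the $J_m$ agree
up to a factor $1+\tO(\La^{-2/3})$. It also follows from \eqref{e:glue} that
\begin{equation}\label{e:conv}
\sum_x|f_{a+b}(x)-(f_a*f_b)(x)|\,\big(1+|x|/\sqrt{v(a+b)}\big)^4\lesssim\La^{-2/3}.
\end{equation}
The weight costs only a power of $\log\La$, because $f_{a+b}\le CZf_a*f_b$ and
$f_a*f_b$ has exponential tails. Thus $\chi(t)=\log(J_m\tau_t)$ is bounded, and
\[
\chi(a+b)=\chi(a)+\chi(b)+\tO(\La^{-2/3}),\qquad
\sigma_{a+b}^2=(\sigma_a^2+\sigma_b^2)(1+\tO(\La^{-2/3})).
\]
For dyadic $t$, both $\chi(t)$ and $2\chi(t/2)$ are therefore
$\mu_t+\tO(\La^{-2/3})$. This gives \eqref{e:double}. With \eqref{e:mass}, it
also gives the other claims for dyadic $t$, as the window contains $O(\log\La)$
dyadic numbers.

Any $t\le N$ in the window is a sum of $O(\log\La)$ dyadic numbers, each at
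least $t/(2\La)$, and a remainder $t_0$ that is zero or lies in
$[t/(2\La),2t/\La]$. In the latter case $\sigma_{t_0}^2\le C\sigma_t^2/\La$.
Doubling $t_0$ until it is of order $t$ shows that
$\chi(t_0)=\tO(\La^{-2/3})$, because $\chi$ is bounded. The claims follow for
$t\le N$, and then for $t\le2N$ by splitting $t$ in two.
\end{proof}

\subsection{Gaussian behaviour}

Let $G_\sigma(x)=(2\pi\sigma^2)^{-2}e^{-|x|^2/2\sigma^2}$ and
$g_t=G_{\sqrt{vt}}$. By Poisson summation, lattice sums of these densities and
of their moments may be computed as integrals, with errors $O(e^{-c\sigma^2})$.

\begin{lemma}\label{lem-clt}
{\rm(H2)} and {\rm(H3)} hold for $t\le2N$. For $N_0/2\le t\le2N$ in the window,
\begin{equation}\label{e:clt}
\|f_t-G_{\sigma_t}\|_1\le C\vep_t\log^2(1/\vep_t).
\end{equation}
\end{lemma}

\begin{proof}
Put $a=\lfloor t/2\rfloor$ and $b=t-a$, so that $\sigma_a^2$ and $\sigma_b^2$
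are $(\frac12+o(1))\sigma_t^2$. Let $G$ be the Gaussian with variance
$\sigma_a^2+\sigma_b^2$. By (H3), Parseval's identity and
$\|f_b\|_2\le\sigma_b^{-2}$, we have $\|f_a*f_b-G\|_2\le C\vep_t\sigma_t^{-2}$.
Use Cauchy--Schwarz on $\B(C\sigma_t\log(1/\vep_t))$, and (H2) outside this
ball. With \eqref{e:conv}, this proves \eqref{e:clt}.

Now let $N<t\le2N$ and $\beta=\sigma_t|k|/4$. By (H3) for $a$ and $b$,
\[
\big|\hat f_a(k)\hat f_b(k)-e^{-(\sigma_a^2+\sigma_b^2)|k|^2/2}\big|\le
\begin{cases}(\frac12+o(1))\vep_a\beta^4&(\beta\le1),\\
(2e^{-4}+o(1))\vep_a&(\beta\ge1).\end{cases}
\]
Since $\vep_a\le\frac32\vep_t$, this is at most
$\frac45\vep_t\min\{1,\beta^4\}$. The difference between
$\hat f_t(k)-e^{-\sigma_t^2|k|^2/2}$ and the function just estimated vanishes to
third order at $0$, by lattice symmetry. By \eqref{e:conv} it is
$\tO(\La^{-2/3})\min\{1,\beta^4\}$. This proves (H3).

By \eqref{e:clt},
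\[
\|f_a*f_b\|_\infty\le\|G_{\sigma_a}\|_\infty+\|f_a-G_{\sigma_a}\|_1\|f_b\|_\infty
\le(\pi^{-2}+o(1))\sigma_t^{-4},
\]
and \eqref{e:glueup} gives the first part of (H2). From $f_t\le CZf_a*f_b$ we
get $\sum_xf_t(x)e^{|x_1|/(0.72\sigma_t)}\le CZ$. By H\"older's inequality,
\[
\sum_x|f_t(x)-G_{\sigma_t}(x)|e^{|x_1|/\sigma_t}
\le C\|f_t-G_{\sigma_t}\|_1^{0.28}Z^{0.72}.
\]
This is $o(1)$, since $Z^{0.72}\le C\min\{\La,\log t\}^{0.12}$ and
$0.28\cdot\frac35>0.12$. As $e^{1/2}<2$, the second part of (H2) follows.
\end{proof}

\subsection{The survival probability}

Let $n\le N$, $|\phi|\le1$ and $M_t=\Eb[\sum_{y\in\xi_n}\phi(y)\mid\F_t]$.
Changing one site of $\xi_t$ changes $M_t$ by at most $\tau_{n-t}\le CZ$, and
$\Eb[|\xi_t|\mid\F_{t-1}]\le2|\xi_{t-1}|$. Reveal the sites of $\xi_t$ one by
one and apply the Burkholder--Rosenthal inequality. With the tree-graph
inequality, we obtain for $t\le N$
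\begin{equation}\label{e:moments}
\Eb\big[|M_t-M_{t-1}|^j\mid\F_{t-1}\big]\le C_jZ^j|\xi_{t-1}|^{j/2}\ \ (j\ge2),
\qquad \Eb|\xi_t|^j\le C_j\ell^{C_j}N^{j-1}\ \ (j\ge1).
\end{equation}

\begin{lemma}\label{lem-laplace}
For $N/2\le n\le N$ and $0<\lambda\le10^3\ell/n$,
\[
1-\Eb e^{-\lambda|\xi_n|}=\frac Z{\lambda^{-1}+VZ^2n/2}
+O\big(\lambda(\La^{-0.3}+\ell^Cn^{-1/2})\big).
\]
Consequently, {\rm(H4)} holds for $t\le2N$.
\end{lemma}

\begin{proof}
Take $\phi=1$, and put $\Gamma_t=\Var(M_t\mid\F_{t-1})$ and
$\lambda_t=(\lambda^{-1}+VZ^2(n-t)/2)^{-1}$. Then
$\lambda_t-\lambda_{t-1}=\frac12VZ^2\lambda_t\lambda_{t-1}$ and
$VZ^2\sum_t\lambda_t^2\le C\lambda$. Taylor's formula and \eqref{e:moments} give
\[
\Eb\big[e^{-\lambda_tM_t}-e^{-\lambda_{t-1}M_{t-1}}\big]
=\tfrac12\lambda_t^2\,\Eb\big[e^{-\lambda_tM_{t-1}}(\Gamma_t-VZ^2M_{t-1})\big]
+O(\lambda\ell^Cn^{-3/2}).
\]
Sum over $1\le t\le n$, and choose $m\le n\La^{-C'}$ with $C'$ large. Discard
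the $t$ within $2m$ of $0$ or $n$, and change $M_{t-1}$ to $M_{t-m}$ in the
exponent on the right. Since $\Eb|M_{t-1}-M_{t-m}|^2\le C\ell^Cm$,
Cauchy--Schwarz shows that this costs $O(\lambda\ell^C\sqrt{m/n})$ in total. We
can now condition on $\F_{t-m}$. By \eqref{e:vertex}, \eqref{e:glue} and Lemma
\ref{lem-slow}, both $\Eb[\Gamma_t\mid\F_{t-m}]$ and $VZ^2M_{t-m}$ are within
$\tO(VZ^3\La^{-1/2})$ of $VZ^2\Eb[|\xi_t|\mid\F_{t-m}]$ in $L^1$. So the sum
that remains is $\tO(\lambda Z\La^{-1/2})=O(\lambda\La^{-0.3})$. The formula
follows, as $1-e^{-\lambda_0M_0}=\lambda_0\tau_n+O(\lambda^2Z^2)$.

By the Harris inequality,
\begin{equation}\label{e:harris}
\theta_{n+n'}\le1-\Eb(1-\theta_{n'})^{|\xi_n|}.
\end{equation}
Take $n=n'=N/2$ and $\lambda=-\log(1-\theta_n)\le400\ell^{1/2}/n$. Then
$\theta_N\le4/(VZN)+o(\ell^{1/2}/N)\le65\ell^{1/2}/N$. Since $\theta_t$
decreases, (H4) follows.
\end{proof}

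\section{Loss of memory}
\label{sec-memory}

In this section we advance (H5). We work with signed measures $\omega$ on
non-empty finite subsets of $\Z^4$, with the norm
$\|\omega\|=\sum_S|\omega(S)||S|$. Let $[A]$ be the point mass at $A$, with
$[\es]=0$. Define $P_t$ linearly by $[A]P_t=\Eb[\xi^A_t]$, which is the law of
$\xi^A_t$ restricted to non-empty sets. Put $\nu_t=[\{0\}]P_t$. Then
$\|\omega P_t\|\le\tau_t\|\omega\|$ and $\|\nu_t\|=\tau_t$.

\begin{lemma}\label{lem-step}
There is an absolute $C_1$ with the following property. Let $r\ge1$ be in the
window and $r\La^{3C_1}\le s\le N$. For every $r$-small $A$ there is a
$c(A)\in[0,|A|]$ with
\[
\|[A]P_s-c(A)\nu_s\|\lesssim|A|Z^2\La^{-3/5}.
\]
\end{lemma}

\begin{proof}
Let $a=\lceil r\La^{C_1}\rceil$, $t=\lceil r\La^{2C_1}\rceil$ and
$\tau^A_t(z)=\Pb(z\in\xi^A_t)$. We first show that the function $\tau^A_t$ is
nearly a multiple of $\tau_t(\cdot)$. We then show that $[A]P_s$ is nearly a
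linear function of $\tau^A_t$.

By \eqref{e:glue}, $\|\tau^A_t-J_m\tau^A_a*\tau_{t-a}\|_1\lesssim|A|Z^3/\La$,
where we choose $m\le a/2$. The function $\tau^A_a$ is negligible outside
$\B(\La^C\sqrt a)$. By \eqref{e:clt}, shifting $\tau_{t-a}(\cdot)$ by a point of
this ball changes it by $\tO(Z\La^{-3/5})$ in norm, if $C_1$ is large. Apply
this to $A$ and to $\{0\}$, and put $c(A)=\Eb|\xi^A_a|/\tau_a$. We get
\begin{equation}\label{e:profile}
\|\tau^A_t-c(A)\tau_t\|_1\lesssim|A|Z\La^{-3/5}.
\end{equation}

Let $\Xi_z$ be the set of sites at time $s$ reached from $(z,t)$. Call $z$ a
{\it leader} if $z\in\xi^A_t$, $\Xi_z\ne\es$, and no $z'\prec z$ in
$\xi^A_t\cap(z+\B_m)$ has $\Xi_{z'}=\Xi_z$. Then $\xi^A_s$ is the union of the
sets $\Xi_z$ over all leaders. With
$\omega^A=\Eb\sum_{z\text{ leader}}[\Xi_z]$, it follows that
\[
\|[A]P_s-\omega^A\|\le2\,\Eb\sum_{z\ne z'\text{ leaders}}|\Xi_z| .
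\]
If two leaders have $\Xi_z=\Xi_{z'}$, then $z'-z\notin\B_m$ and
$|\Xi_z|=|\Xi_z\cap\Xi_{z'}|$. Since
$\Eb|\Xi_z\cap\Xi_{z'}|=\tau_{s-t}q_{s-t}(z'-z)$, such pairs contribute
$\tO(|A|Z^3/\La)$, by \eqref{e:farpairs}.

Suppose instead that $y\in\Xi_z$ and $\es\ne\Xi_{z'}\ne\Xi_z$. Then there are
disjoint paths from $z$ and from $z'$ to time $s$, one of which ends at $y$. To
see this, note that a path to a point outside $\Xi_z$ cannot meet any path from
$z$, and likewise for $z'$. If $\Xi_{z'}\not\subset\Xi_z$, join $z$ to $y$ and
$z'$ to $\Xi_{z'}\setminus\Xi_z$. If $y\notin\Xi_{z'}$, join $z$ to $y$ and $z'$
to any point. In the remaining case, join $z'$ to $y$ and $z$ to
$\Xi_z\setminus\Xi_{z'}$. By the BK and tree-graph inequalities and (H4), these
pairs contribute at most
\[
2\tau_{s-t}\theta_{s-t}\Eb|\xi^A_t|^2\le\La^C|A|t/s\le|A|/\La .
\]

Given the bonds after time $t$, and when $\Xi_z\ne\es$, the event that $z$ is a
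leader is given by a test $T^z$ that does not depend on $A$. Its forbidden set
lies in $z+\B_m$ and in the backward cluster of any point of $\Xi_z$. So it has
size $r_m$, outside a negligible event, on which we take $T^z=(\es,\es)$
instead. By (H5) and the translation invariance of the future,
\[
\Big\|\omega^A-\sum_z\tau^A_t(z)\,\omega_z\Big\|\le\delta|A|,\qquad
\text{where }\omega_z=\Eb\big(\Pi_m(T^z)[\Xi_z]\big).
\]
Since $\|\omega_z\|\le\tau_{s-t}\le CZ$, the lemma follows from these estimates
for $A$ and for $\{0\}$, together with \eqref{e:profile}.
\end{proof}

Lemma \ref{lem-step} gains only a small power of $\La$, but it is linear and
can be iterated.

\begin{prop}\label{prop-memory}
Suppose that $\B_N\ne\es$. Then {\rm(H5)} holds for $m=N$. Moreover, for every
$r_N$-small $A$, with $c_N(A)=\Eb|\xi^A_N|/\tau_N$,
\begin{equation}\label{e:memory}
\|[A]P_N-c_N(A)\nu_N\|\le\La^{-K}|A| .
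\end{equation}
\end{prop}

\begin{proof}
Let $t$ be in the window, and let $s=\lceil t\La^{C_2}\rceil$ with $C_2$ a large
absolute constant. Assume $t+s\le N$. If $\omega$ is carried by $\La^Ct$-small
sets, then by Lemma \ref{lem-step}, $\omega P_s$ is within
$\tO(Z^2\La^{-3/5}\|\omega\|)$ of $c(\omega)\nu_s$, where
$|c(\omega)|\le\|\omega\|$. By Lemma \ref{lem-reg} this applies to $\nu_t$, and
comparing norms shows that $c(\nu_t)\asymp1$. Eliminating $\nu_s$, we get
\begin{equation}\label{e:contract}
\inf_c\|\omega P_s-c\nu_{t+s}\|\le\tO(Z^3\La^{-3/5})\|\omega\|
\le\La^{-1/11}\|\omega\| .
\end{equation}

Let $T=(B,B')$ be a test of size $r_N$. Reveal the last layer of bonds before
time $N$, and its copy. Let $F$ be the set of sites with an occupied bond to
$0$. Let $G$ be the set of sites with an occupied bond to $B$, or with a bond to
$B'$ that is occupied in the copy. Then $T_N(0)$ occurs exactly when
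$\xi^A_{N-1}$ meets $G\cup F$ but not $G$. Put
$\omega_t=\Eb([G\cup F]-[G])P_{t-1}$. Reversing time,
\begin{equation}\label{e:dual}
\Pb^A(T_N(0))=\omega_N\{S:S\cap A\ne\es\},\qquad
\Pb(0\in\xi^A_N)=\nu_N\{S:S\cap A\ne\es\}.
\end{equation}

Let $t_0=\lceil\La^2r_N\rceil$, so that $G\cup F$ is $(t_0-1)$-small and
$|F|\le C\La$. Given the cluster of $G$, the probability that
$\xi^{G\cup F}_t\ne\xi^G_t$ is at most $|F|\theta_t$, since this needs a path
from $F$ to time $t$ that avoids that cluster. Hence, by (H4),
\[
\|\omega_{t_0}\|\le\Eb\big[(2|G|\theta_{t_0-1}+1)|F|\big]\tau_{t_0-1}\le\La^C .
\]
For $t\ge t_0$, both $\omega_t$ and $\nu_t$ are carried by $\La^Ct$-small sets,
up to negligible parts. So we can apply \eqref{e:contract} to
$\omega_t-c\nu_t$, and repeat this $\lceil11(K+C+2)\rceil$ times. We choose
$W_0$ so large that these steps end before time $N$. Evolving for the remaining
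time costs a factor at most $\La$. Thus $\|\omega_N-c\nu_N\|\le\La^{-K-1}$ for
some $c$.

Summing \eqref{e:dual} over singletons $A$ gives
$\sum_S\omega_N(S)|S|=\tau_N\Pi_N(T)$. So $|c-\Pi_N(T)|\tau_N\le\La^{-K-1}$, and
$\omega'=\omega_N-\Pi_N(T)\nu_N$ has norm at most $\La^{-K}$. Now (H5) holds
with $h(x)=\sum_{S\ni x}|\omega'(S)|$. The same iteration, applied to
$\omega_t=|A|^{-1}[A]P_t$, proves \eqref{e:memory}.
\end{proof}

\section{The logarithmic corrections}
\label{sec-flow}

We now compute how $V$, $J$ and $v$ change when the scale doubles. The relevant
coupling constant is
\[
\kappa_N=\frac{V_{N/2}^2}{32\pi^2J_{N/2}^3v_N^2}
=\frac{V^2Z^3}{32\pi^2v^2}\big(1+\tO(\La^{-1/2})\big)\asymp\frac1\La .
\]

\begin{prop}\label{prop-flow}
We have $|V_N-V_{N/2}|+|J_N-J_{N/2}|\lesssim\alpha^2$. If $N\ge e^L$, then up to
errors $O(\La^{-8/7})$,
\[
\log\frac{V_N}{V_{N/2}}=-4\kappa_N\log2,\qquad
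\log\frac{J_N}{J_{N/2}}=-\kappa_N\log2,\qquad
\log\frac{v_{2N}}{v_N}=\tfrac12\kappa_N\log2 .
\]
\end{prop}

In the proof we put $R=\rho_{N/2}$, choose $m_1\le\La^{-2K}R^2$, and put
$\rho=\rho_{m_1}$. When $N\ge e^L$, every scale in the window is larger than any
power of $\La$ that we use. A point of a set $I$ is a {\it $\rho$-minimum} if no
point of $I$ within distance $\rho$ precedes it.

\subsection{The three-point function to leading order}

\begin{lemma}\label{lem-lead}
Let $N\ge e^L$, and put
\[
S(z,u)=VZ^3\sum_{s=1}^Ng_{2s}(u)\,g_{N-s/2}(z+u/2),\qquad
\Delta(u)=\sum_z|\Pb(z,z+u\in\xi_N)-S(z,u)| .
\]
Then $\big(\sum_{|u|>R}\Delta(u)^2\big)^{1/2}\lesssim\La^{-1/4}Z\alpha$.
\end{lemma}

\begin{proof}
Compare \eqref{e:three}, for $t=N$, with $S$ term by term. Let $\Delta_s(u)$ be
the absolute difference of the terms with index $s$, summed over $z$. We have
\[
\int g_{N-s}(x)g_s(z-x)g_s(z+u-x)\,dx=g_{2s}(u)g_{N-s/2}(z+u/2).
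\]
So for $s,N-s\ge2m_1$, \eqref{e:vertex}, \eqref{e:clt} and Lemma \ref{lem-slow}
give $\|\Delta_s\|_1\lesssim\La^{-1/2}VZ^3$. By \eqref{e:pers},
$\|\Delta_s\|_\infty\lesssim VZ^3(vs)^{-2}$. Hence
$\|\Delta_s\|_2\lesssim\La^{-1/4}Z\alpha/s$, and the sum over these $s$ costs a
factor $O(\log\La)$. As in the proof of Lemma \ref{lem-upper}(a), the other
terms contribute at most $\La^{-1}Z\alpha\psi(u)$ for $|u|>R$. Their total for
$|u|>\La^C\sqrt N$ is negligible.
\end{proof}

Let $\Ab=\B_N\setminus\B_{N/2}$. For $N\ge e^L$, the radii of this annulus have
ratio $\sqrt2\,(1+\tO(1/\La))$, so that
$\sum_{u\in\Ab}|u|^{-4}=\pi^2\log2+\tO(1/\La)$. For $u\in\Ab$, the sum
$\sum_{s\le N}g_{2s}(u)$ equals $\int_0^\infty g_{2s}(u)\,ds=(4\pi^2v|u|^2)^{-1}$
up to a factor $1+O(1/\La)$. So Lemma \ref{lem-lead} gives
\begin{equation}\label{e:annulus}
J_{m_1}\sum_{u\in\Ab}q_N(u)^2=\frac{\alpha^2\log2}{16\pi^2Z}+\tO(\La^{-5/4})
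=2\kappa_N\log2+\tO(\La^{-5/4}).
\end{equation}

\subsection{Proof of Proposition \ref{prop-flow}}

\noindent{\it The vertex factor.}
Work under $\Pi_N^{\otimes3}$, and let
$X=\one\{\I\cap\B_{N/2}=\es,\ \I\cap\Ab\ne\es\}$. By replacement at scale $N/2$,
we have $V_{N/2}-V_N=\Eb X+O(\delta)$. This is $\tO(\alpha^2)$ by
\eqref{e:bubble}, and the same argument applies to $J$.

Now let $N\ge e^L$. Let $X'$ be $\one\{\I\cap\B_{m_1}=\es\}$ times the number of
$\rho$-minima of $\I$ in $\Ab$. Suppose that $\I\cap\B_N$ has diameter at most
$\rho$, and that no point of $\I$ is within $\rho$ of the two spheres bounding
$\Ab$. Then $X=X'$. It follows that $|X-X'|$ is at most the number of points of
$\I$ within $\rho$ of these spheres, plus
\begin{equation}\label{e:pairs}
\one\{\I\cap\B_{m_1}=\es\}\ \#\{(u,u')\in(\I\cap\B_N)^2:|u-u'|>\rho\}.
\end{equation}
By \eqref{e:crude}, the first number has mean at most $\La^C\rho/R\le\delta$. In
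\eqref{e:pairs} the points $0,u,u'$ are more than $\rho$ apart. Choose
$m_2\le\La^{-2K}\rho^2$, weaken the indicator to $\I\cap\B_{m_2}=\es$, and use
replacement at scale $m_2$. By Lemma \ref{lem-upper}, the mean of
\eqref{e:pairs} is
\[
\lesssim\delta+V\sum_{u,u'}q_N(u,u')\big(q_N(u,u')+q_N(u)q_N(u')\big)
\lesssim VZ^2\alpha^4\lesssim V\La^{-4/3},
\]
where the sum is over $u,u'\in\B_N$ with $|u|,|u'|,|u-u'|>\rho$.

It remains to compute $\Eb X'$. By \eqref{e:crude}, the expected number of
pairs $u\in(\xi\cup\xi')\cap\eta$, $u'\in(\xi\cup\xi')\cap\zeta$ with
$|u-u'|\le\rho$ and one of the points in $\Ab$ is at most
$\La^C\rho^2/R^2\le\delta$. Apart from points in such pairs, the $\rho$-minima
of $\I$ in $\Ab$ are those of $\xi'\cap\eta$ together with those of
$\xi'\cap\zeta$. Interchange $\xi$ and $\xi'$ near $u$, and use replacement at
scale $m_1$ with marked points $0$ and $u$. By \eqref{e:annulus},
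\[
\Eb X'=2V_{m_1}J_{m_1}\sum_{u\in\Ab}q_N(u)^2+O(\delta)
=V\big(4\kappa_N\log2+\tO(\La^{-5/4})\big).
\]

\medskip\noindent{\it The junction factor.}
Repeat the argument with two clusters, with $\{u\in\xi\cap\eta:u\prec0\}$ in
place of $\I$. The points of $\Ab$ within $\rho$ of the hyperplane $u_1=0$ are
discarded like those near the spheres. There is now one type of intersection,
in half of the annulus. Hence
\[
J_{N/2}-J_N=\tfrac12J_{m_1}^2\sum_{u\in\Ab}q_N(u)^2+\tO(J_{N/2}\La^{-4/3})
=J_{N/2}\big(\kappa_N\log2+\tO(\La^{-5/4})\big).
\]

\medskip\noindent{\it The diffusion constant.}
Let $I=\xi_N\cap\eta^y_N$. Let $Y_1$ count its $R$-minima, and let $Y_2$ count
the ordered pairs of $\rho$-minima more than $R$ apart. Let $Y_3$ count the
triples in $I$ with mutual distances greater than $\rho/2$, and let $Y_4$ count
the pairs in $I$ whose distance lies in $[R-\rho,R+\rho]$. We claim that
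\[
\big|\one\{I\ne\es\}-Y_1+\tfrac12Y_2\big|\le C(Y_3+Y_4).
\]
If $Y_3=Y_4=0$, then $I$ has diameter less than $R$, or else consists of two
groups of diameter at most $\rho$ that are more than $R$ apart. In both cases
the left side is zero. In general, if there are $j$ $\rho$-minima, then the left
side is at most $1+j+j^2$ and $Y_3\ge\binom j3$. This proves the claim.

By \eqref{e:crude}, $\sum_y\Eb Y_4\le\delta$. By Lemma \ref{lem-upper}(b),
$\sum_y\Eb Y_3\lesssim Z^4\alpha^4\lesssim Z\La^{-7/6}$. Replacement gives, with
errors whose sum over $y$ is at most $\delta$,
\[
\Eb Y_1=J_{N/2}(\tau_N*\tau_N)(y),\qquad
\Eb Y_2=J_{m_1}^2\sum_z\sum_{|u|>R}\Pb(z,z+u\in\xi_N)\Pb(z,z+u\in\eta^y_N).
\]
Insert Lemma \ref{lem-lead} for both probabilities. By Cauchy--Schwarz and
\eqref{e:bubble}, the total error is $\tO(\La^{-1/4}\alpha^2)$. With
$c_{s,s'}=\sum_{|u|>R}g_{2s}(u)g_{2s'}(u)$, we obtain
\begin{equation}\label{e:firstorder}
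\tau_{2N}(y)=J_{N/2}(\tau_N*\tau_N)(y)
-\tfrac12V^2Z^4\sum_{s,s'=1}^Nc_{s,s'}\,g_{2N-(s+s')/2}(y)+E(y),
\end{equation}
where $\|E\|_1\lesssim Z\La^{-7/6}$.

Multiply \eqref{e:firstorder} by $y_1^2-2Nv$ and sum over $y$. The convolution
term vanishes. The function $E$ has exponential tails because the other terms
do. Therefore
\[
2N\tau_{2N}(v_{2N}-v)=\tfrac14vV^2Z^4\sum_{s,s'=1}^N(s+s')c_{s,s'}
+\tO(vNZ\La^{-7/6}).
\]
Including the points $|u|\le R$ changes the last sum by at most
$CR^2v^{-3}\log N$. Since $\int g_{2s}g_{2s'}=(4\pi v(s+s'))^{-2}$, that sum is
$(4\pi v)^{-2}\,2N\log2\,(1+O(1/\La))$. We conclude that
$v_{2N}/v-1=\frac12\kappa_N\log2+\tO(\La^{-7/6})$. \qed

\subsection{Completion of the induction}
\label{sec-close}

\noindent{\it Proof of Proposition \ref{prop-ind}.}
By induction, $\mathrm H(n)$ and the results above hold for all dyadic
$N_0\le n\le N$. We have advanced (H2)--(H5), so only (H1) remains.

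There are at most $2L$ dyadic scales below $e^L$. At each of them, $V_{n/2}$,
$J_{n/2}$ and $v_n$ change by a factor $1+\tO(L^{-2})$, by Lemma \ref{lem-slow}
and Proposition \ref{prop-flow}. So $V_{n/2}$, $J_{n/2}$ and $v_n/v_1$ are
$1+o(1)$ for $n<2e^L$, as is $\ell_n$. For $n\ge e^L$, Proposition
\ref{prop-flow} gives
\[
\log(\kappa_{2n}/\kappa_n)=(-8+3-1)\kappa_n\log2+O(\La_n^{-8/7}),
\]
and hence
\begin{equation}\label{e:kappa}
\kappa_{2n}^{-1}-\kappa_n^{-1}=6\log2+O(\La_n^{-1/7}).
\end{equation}
Thus $\kappa_n=(1+o(1))\kappa_*/\ell_n$ for all dyadic $N_0\le n\le2N$.
Moreover, the logarithms of
\begin{equation}\label{e:invariants}
V_{n/2}\,\kappa_n^{-2/3},\qquad J_{n/2}\,\kappa_n^{-1/6},\qquad v_n\,\kappa_n^{1/12}
\end{equation}
change by $O(\La_n^{-8/7})$ when $n\ge e^L$ doubles. The sum of these errors
over all dyadic $n$ is $O(L^{-4/7})$. With Lemma \ref{lem-slow}, it follows that
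the three numbers in (H1) are $1+o(1)$, for $t\le2N$ and $m\le N$. \qed

\medskip\noindent{\it Proof of Theorem \ref{thm-log}.}
Let $\mathcal P_+$ and $\mathcal P_-$ be the sets of $p\in[1-1/L,1+1/L]$ for
which the inequality in \eqref{e:mass} fails at some first dyadic $t$, with
$\mu_t>0$ and $\mu_t<0$ respectively. By \eqref{e:massbase}, each contains an
endpoint of the interval. If equality holds in \eqref{e:mass} at some $t'<t$,
then \eqref{e:double} or \eqref{e:massbase} shows that $t=2t'$ and that $\mu_t$
has the sign of $\mu_{t'}$. Since each $\mu_t$ is continuous in $p$, both sets
are therefore relatively open. They are disjoint, so some $p$ lies in neither.

For this $p$, \eqref{e:mass} and $\mathrm H(N)$ hold for all $N$. As
$\theta_t\to0$, we have $p\le p_c$. As $\sum_t\tau_t=\infty$, we have $p\ge p_c$
\cite{AB}. From now on $p=p_c$ and $L$ is fixed, and $o(1)$ refers to
$n\to\infty$. Then $\La\asymp\ell\to\infty$, so our estimates hold for a window
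with any fixed $W$.

By \eqref{e:kappa}, $\kappa_n\sim1/(6\log n)$. The sequences
\eqref{e:invariants} have positive finite limits. With Lemma \ref{lem-slow},
this gives the asymptotics of $\tau_n$ and $R_n^2$, and shows that $V$ is
asymptotic to a multiple of $(\log N)^{-2/3}$.

Apply Lemma \ref{lem-laplace} with $\lambda=\ell^{0.6}/n$. Then
$\lambda VZ^2n\to\infty$, and the error term is $O(\ell^{0.3}/n)$. So
$1-\Eb e^{-\lambda|\xi_n|}\sim2/(VZn)\asymp\ell^{1/2}/n$. This is a lower bound
for $\theta_n$. By (H4) and \eqref{e:harris}, it is an upper bound for
$\theta_{n+n'}$ when $n'\ge n\ell^{-0.05}$ and $n$ is large. Hence
\begin{equation}\label{e:theta}
\theta_n\sim\frac2{VZn}\qquad(N/2\le n\le N).
\end{equation}
Finally,
\[
\frac{\tau_n}{\theta_n^2R_n^4}\sim\frac{V^2Z^3}{64v^2}\sim\frac{\pi^2}2\kappa_N
\sim\frac{\pi^2}{12\log n},
\]
which is the relation between the constants. \qed

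\section{Convergence to SBM and to ICSBM}
\label{sec-limit}

\subsection{Convergence of the moment measures}

\noindent{\it Proof of Theorem \ref{thm-sbm}.}
Consider times $n_1,\dots,n_l\le N$, where $N\ge n$ is dyadic and of order $n$.
Put $H=VZ^2n$. By \eqref{e:theta}, $2\tau_n/\theta_n\sim H$ and
$2/\theta_n\sim H/Z$. Let
\[
Y_t(k)=\sum_{y\in\xi_t}e_k(y/R_n),\qquad M^j_t=\Eb[Y_{n_j}(k_j)\mid\F_t].
\]
Choose $m\le n\La^{-W}$, with $W$ large in terms of $l$, and put
\[
\bar\Gamma^{ij}_t=\Eb\big[(M^i_t-M^i_{t-1})(M^j_t-M^j_{t-1})\mid\F_{t-m}\big]
=\sum_{y,y'}e_{k_i}(y/R_n)e_{k_j}(y'/R_n)\Eb[\Gamma_t(y,y')\mid\F_{t-m}].
\]
Constants may now depend on $l$ and $\vec k$. We claim that
\begin{equation}\label{e:ito}
\Eb\prod_{j=1}^lY_{n_j}(k_j)=\sum_{i<j}\ \sum_{t=2m}^{n_i\wedge n_j-2m}
\Eb\Big[\bar\Gamma^{ij}_t\prod_{h\ne i,j}M^h_{t-m}\Big]+o(ZH^{l-1})\qquad(l\ge2).
\end{equation}
To see this, expand $\prod_jM^j_t-\prod_jM^j_{t-1}$ in the increments, and use
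\eqref{e:moments} and H\"older's inequality. Terms with one increment have mean
zero. Terms with three or more contribute $O(\ell^Cn^{l-3/2})$ in total, and
$\prod_jM^j_0=O(\ell^C)$. In the terms with two increments, discard the extreme
values of $t$ and change $M^h_{t-1}$ to $M^h_{t-m}$. This costs
$O(\ell^Cn^{l-1}\sqrt{m/n})$, and \eqref{e:ito} follows.

First take $\vec k=0$. By \eqref{e:vertexup} and H\"older's inequality, each
summand in \eqref{e:ito} is at most $CVZ^2\max_{t\le N}\Eb|\xi_t|^{l-1}$. By
induction on $l$,
\begin{equation}\label{e:sharp}
\max_{t\le N}\Eb|\xi_t|^l\le C_lZH^{l-1}.
\end{equation}

We now show by induction that
$(ZH^{l-1})^{-1}\Eb\prod_jY_{n_j}(k_j)\to\hat M^{(l)}_{\vec t}(\vec k)$ whenever
$n_j/n\to t_j>0$. For $l=1$ this follows from \eqref{e:clt}. In \eqref{e:ito},
discard also the $t$ within $2m$ of some $n_h$, and put
$w_h=\exp(-|k_h|^2(n_h-t)_+/8n)$. If $n_h<t$, then $M^h_{t-m}=Y_{n_h}(k_h)$. By
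\eqref{e:vertex}, \eqref{e:glue}, \eqref{e:clt} and Lemma \ref{lem-slow},
uniformly in $t$,
\begin{align*}
\Eb\big|\bar\Gamma^{ij}_t-VZ^2w_iw_j\Eb[Y_t(k_i+k_j)\mid\F_{t-m}]\big|&=o(VZ^3),\\
\Eb\big|M^h_{t-m}-w_h\Eb[Y_t(k_h)\mid\F_{t-m}]\big|&=o(Z)\qquad(n_h>t).
\end{align*}
We may substitute these approximations one at a time. Indeed, for a remainder
$U$ and the product $\Theta$ of the other factors,
\begin{equation}\label{e:cs}
(\Eb|U\Theta|)^2\le\Eb|U|\cdot\Eb|U\Theta^2|,
\end{equation}
and the last factor is controlled by \eqref{e:vertexup} and \eqref{e:sharp}. We
may then change $\Eb[Y_t(k)\mid\F_{t-m}]$ to $Y_t(k)$, since their difference
has second moment $O(\ell^Cm)$. Each summand is now a moment of order $l-1$. By
induction and dominated convergence, the limit is
\[
\sum_{i<j}\int_0^{t_i\wedge t_j}
\hat M^{(l-1)}_{s,(s\wedge t_h)_{h\ne i,j}}\big(k_i+k_j,(k_h)_{h\ne i,j}\big)
\prod_{h=1}^le^{-|k_h|^2(t_h-s)_+/8}\,ds .
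\]
This is the sum over trees for $\hat M^{(l)}_{\vec t}(\vec k)$, split at the
last branching time.

Under $\N_0$ weighted by $X_1(1)$, the total masses have exponential tails. So
by the method of moments, the finite-dimensional distributions under
$(2/\theta_n)\Pb$ weighted by $X_{n,1}(1)$ converge. The reciprocal of the
weight has mean $2$, both for each $n$ and in the limit, so it is uniformly
integrable. Removing the weight gives the second assertion. \qed

\subsection{The incipient infinite cluster}

\noindent{\it Proof of Theorem \ref{thm-iic}.}
A given finite set $A$ is $r_N$-small for all large $N$. Apply $P_{n-N}$ to the
measure in \eqref{e:memory}. We get
\[
\big|\Eb|\xi^A_n|-c_N(A)\tau_n\big|\le\La^{-K}|A|\tau_{n-N},\qquad
\big|\Pb(\xi^A_n\ne\es)-c_N(A)\theta_n\big|\le\La^{-K}|A|\theta_{n-N}.
\]
Let $n\to\infty$ and then $N\to\infty$. By Theorem \ref{thm-log}, the ratios
$\Eb|\xi^A_n|/\tau_n$ and $\Pb(\xi^A_n\ne\es)/\theta_n$ have a common limit
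$\capa(A)\in[0,|A|]$, and
\begin{equation}\label{e:cap}
|\capa(A)-c_N(A)|\le\La^{-K}|A|\qquad\text{for $r_N$-small }A .
\end{equation}
By the Markov property, both limits in the theorem equal
$\Eb[\one_E\capa(\xi_t)]$ when $E\in\F_t$. These probability measures are
consistent in $t$, so they extend to a measure $\Pb_\infty$. The cluster is
infinite because $\capa(\es)=0$.

Let $\Theta=\prod_jX_{n,t_j}(e_{k_j})$ and $\bar n=\max_j\lfloor nt_j\rfloor$,
and choose $m\le\bar n$. Take a dyadic $N$ of order $n\La_n^{W_0+C}$, so that
$\xi_{\bar n}$ is $r_N$-small outside a negligible event. Put
\[
U=Z\capa(\xi_{\bar n})-\Eb\big[|\xi_{\bar n+m}|\mid\F_{\bar n}\big].
\]
We have $Zc_N(\xi_{\bar n})=\Eb[|\xi_{\bar n+N}|\mid\F_{\bar n}]$. So
\eqref{e:cap}, Lemma \ref{lem-slow} and \eqref{e:glue}, with $a=\bar n+m$ and
$b=N-m$, give $\Eb|U|\lesssim Z\La^{-1/2}$. Also $|U|\le CZ|\xi_{\bar n}|$.
Since $Z\sim\tau_n$, \eqref{e:sharp} at scale $n$ gives
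$\Eb|U\Theta^2|\le CZ^2$. By \eqref{e:cs}, $\Eb|U\Theta|=o(Z)$. Therefore
\[
\Eb_\infty\Theta=\Eb[\Theta\capa(\xi_{\bar n})]
=\tau_n^{-1}\Eb\big[\Theta\,|\xi_{\bar n+m}|\big]+o(1).
\]
Along any subsequence on which $(\bar n+m)/n\to t$, the right side converges to
$\hat M^{(l+1)}_{t,\vec t}(0,\vec k)$, by the proof of Theorem \ref{thm-sbm}.
Since $t\ge\max_jt_j$, this is the moment measure of ICSBM. The
finite-dimensional distributions converge by the method of moments. \qed

\subsection{Discussion and notes}

The exponents in Theorem \ref{thm-log} come from the physics literature
\cite{JS}, and Proposition \ref{prop-flow} is a rigorous form of the one-loop
renormalisation group equations. Theorems \ref{thm-sbm} and \ref{thm-iic} are
modelled on the statements for $d>4$ in \cite{HS03,HHS02,H06}. There the
amplitude, the vertex factor and the diffusion constant have finite positive
limits, whereas here they behave like $(\log n)^{1/6}$, $(\log n)^{-2/3}$ and
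$(\log n)^{1/12}$. That moments and the survival probability together give the
conditional laws was shown in general by Holmes and Perkins \cite{HP}.

Logarithmic corrections at an upper critical dimension are known for several
other models. Examples are weakly self-avoiding walk \cite{BBS}, and
hierarchical and long-range percolation \cite{Hu22,Hu25}. Super-Brownian limits
with logarithmic normalisations hold for the two-dimensional voter model
\cite{CDP} and the four-dimensional uniform spanning tree \cite{Liu}. The
closest work in spirit is Hutchcroft's \cite{Hu25}, which also finds the flow of
a vertex factor by probabilistic means. It relies on the long-range bonds, and
does not apply to models of finite range.

Several ideas in the proof have earlier sources. The critical point is selected
during an induction on time in \cite{HS02}. Kesten \cite{Ke} constructed an
incipient infinite cluster by forgetting the initial condition one scale at a
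time, and \cite{CCHS25} does this in high dimensions. Vertex factors are
described by local non-intersection probabilities in \cite{BH,CCHS26}, and
$\capa(A)$ is an oriented analogue of the capacity in \cite{ASS}. Replacing a
conditional variance by a multiple of the mass is central to the martingale
approach of \cite{CDP,DP}. What is needed in addition at $d=4$ is a loss of
memory that beats every power of $\log n$, proved inside the same induction as
the bounds on which it depends.

Our results need $L$ to be large, and concern $p=p_c$ and finite-dimensional
distributions. We have not treated the nearest-neighbour model, tightness on
path space, or the corrections as $p\to p_c$.

\begin{thebibliography}{99}
\small
\bibitem{AB} M.~Aizenman and D.J.~Barsky. Sharpness of the phase transition in
percolation models. {\it Comm. Math. Phys.} {\bf 108} (1987), 489--526.

\bibitem{AN} M.~Aizenman and C.M.~Newman. Tree graph inequalities and critical
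behavior in percolation models. {\it J. Statist. Phys.} {\bf 36} (1984),
107--143.

\bibitem{ASS} A.~Asselah, B.~Schapira and P.~Sousi. Capacity in high dimensional
critical percolation. arXiv:2509.21253.

\bibitem{BBS} R.~Bauerschmidt, D.C.~Brydges and G.~Slade. Logarithmic correction
for the susceptibility of the 4-dimensional weakly self-avoiding walk: a
renormalisation group analysis. {\it Comm. Math. Phys.} {\bf 337} (2015),
817--877.

\bibitem{BH} A.~Blanc-Renaudie and T.~Hutchcroft. Super-Brownian limits and the
$k$-point function for high-dimensional percolation. arXiv:2607.22387.

\bibitem{CCHS25} S.~Chatterjee, P.~Chinmay, J.~Hanson and P.~Sosoe. Robust
construction of the incipient infinite cluster in high dimensional critical
percolation. arXiv:2502.10882.

\bibitem{CCHS26} S.~Chatterjee, P.~Chinmay, J.~Hanson and P.~Sosoe. Convergence
of $k$-point functions in high dimensional percolation. arXiv:2604.08462.

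\bibitem{CDP} J.T.~Cox, R.~Durrett and E.A.~Perkins. Rescaled voter models
converge to super-Brownian motion. {\it Ann. Probab.} {\bf 28} (2000), 185--234.

\bibitem{DP} R.~Durrett and E.A.~Perkins. Rescaled contact processes converge to
super-Brownian motion in two or more dimensions. {\it Probab. Theory Related
Fields} {\bf 114} (1999), 309--399.

\bibitem{Gr} P.~Grassberger. Logarithmic corrections in $(4+1)$-dimensional
directed percolation. arXiv:0904.0804.

\bibitem{Grim} G.~Grimmett. {\it Percolation}, 2nd edition. Springer, 1999.

\bibitem{H06} R.~van der Hofstad. Infinite canonical super-Brownian motion and
scaling limits. {\it Comm. Math. Phys.} {\bf 265} (2006), 547--583.
arXiv:math/0405328.

\bibitem{HHS02} R.~van der Hofstad, F.~den Hollander and G.~Slade. Construction
of the incipient infinite cluster for spread-out oriented percolation above
$4+1$ dimensions. {\it Comm. Math. Phys.} {\bf 231} (2002), 435--461.

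\bibitem{HHS07} R.~van der Hofstad, F.~den Hollander and G.~Slade. The survival
probability for critical spread-out oriented percolation above $4+1$ dimensions.
I, {\it Probab. Theory Related Fields} {\bf 138} (2007), 363--389; II,
{\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 43} (2007), 509--570.

\bibitem{HH13} R.~van der Hofstad and M.~Holmes. The survival probability and
$r$-point functions in high dimensions. {\it Ann. of Math.} {\bf 178} (2013),
665--685.

\bibitem{HSa} R.~van der Hofstad and A.~Sakai. Gaussian scaling for the critical
spread-out contact process above the upper critical dimension. {\it Electron. J.
Probab.} {\bf 9} (2004), 710--769.

\bibitem{HS02} R.~van der Hofstad and G.~Slade. A generalised inductive approach
to the lace expansion. {\it Probab. Theory Related Fields} {\bf 122} (2002),
389--430.

\bibitem{HS03} R.~van der Hofstad and G.~Slade. Convergence of critical oriented
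percolation to super-Brownian motion above $4+1$ dimensions. {\it Ann. Inst. H.
Poincar\'e Probab. Statist.} {\bf 39} (2003), 413--485.

\bibitem{HP} M.~Holmes and E.~Perkins. Weak convergence of measure-valued
processes and $r$-point functions. {\it Ann. Probab.} {\bf 35} (2007),
1769--1782.

\bibitem{Hu22} T.~Hutchcroft. Critical cluster volumes in hierarchical
percolation. arXiv:2211.05686.

\bibitem{Hu25} T.~Hutchcroft. Critical long-range percolation III: The upper
critical dimension. arXiv:2508.18809.

\bibitem{JS} H.-K.~Janssen and O.~Stenull. Logarithmic corrections in directed
percolation. {\it Phys. Rev. E} {\bf 69} (2004), 016125. arXiv:cond-mat/0309627.

\bibitem{Ke} H.~Kesten. The incipient infinite cluster in two-dimensional
percolation. {\it Probab. Theory Related Fields} {\bf 73} (1986), 369--394.

\bibitem{Liu} R.~Liu. Local scaling limit of the four-dimensional uniform
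spanning tree. arXiv:2611.03582.

\bibitem{NY} B.G.~Nguyen and W.-S.~Yang. Gaussian limit for critical oriented
percolation in high dimensions. {\it J. Statist. Phys.} {\bf 78} (1995),
841--876.

\bibitem{Sa02} A.~Sakai. Hyperscaling inequalities for the contact process and
oriented percolation. {\it J. Statist. Phys.} {\bf 106} (2002), 201--211.
\end{thebibliography}

\end{document}
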